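# The minimax rate for estimating a mixture of $k$ Gaussians with unequal covariances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider mixtures of $k$ Gaussians in $\mathbb R^d$ with unknown weights, means and covariances. The parameters are bounded, but we assume no separation and no lower bound on the weights. For every fixed $k\ge2$, the minimax Wasserstein risk for the parameters is of order $\min\{1,(d^2/n)^{1/4}+n^{-1/(8k-4)}\}$, uniformly in $n$ and $d$. In fixed dimension, the local minimax rate near a mixture with $k_0<k$ components is $n^{-1/(8(k-k_0)+4)}$. Maximum likelihood attains the fixed-dimension rates up to a logarithm.

## 1. Introduction

### 1.1 Results

Fix $k\ge2$ and $R>0$. A parameter $\theta=(\mu,A)$ stands for the law $N(\mu,I+A)$ on $\mathbb R^d$. Let
$$\Theta=\{(\mu,A):\ |\mu|\le R,\ \|A\|_F\le R,\ I+A\succeq0\}.$$
Let $\mathcal G$ be the set of probability measures on $\Theta$ with at most $k$ atoms. We observe $n$ independent samples from $P_G=\int N(\mu,I+A)\,dG$, where $G\in\mathcal G$. The loss is the Wasserstein distance $W_1$ for the metric $|\theta-\theta'|=|\mu-\mu'|+\|A-A'\|_F$.

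Unless stated otherwise, constants, including those in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $k$ and $R$.

**Theorem 1.** For all $n,d\ge1$,
$$\inf_{\hat G}\sup_{G\in\mathcal G}\mathbb E\,W_1(\hat G,G)\asymp\min\Big\{1,\ \Big(\frac{d^2}{n}\Big)^{1/4}+n^{-1/(8k-4)}\Big\}.$$

Equivalently, the sample complexity at small accuracy $\varepsilon$ is of order $d^2/\varepsilon^4+1/\varepsilon^{8k-4}$.

The exponent $8k-4$ comes from an inverse inequality. Let $\mathsf W_p$ be the Wasserstein distance of order $p$ for the parabolic metric
$$\rho(\theta,\theta')=\max\{|\mu-\mu'|,\ \|A-A'\|_{\rm op}^{1/2}\}.$$

**Theorem 2.**

(a) For all $d$ and all $G,G'\in\mathcal G$, we have $\mathsf W_{4k-2}^{4k-2}(G,G')\lesssim \mathrm{TV}(P_G,P_{G'})$.

(b) Let $G_0\in\mathcal G$ have exactly $k_0$ atoms, and put $p=4(k-k_0)+2$. Then $\mathsf W_p^p(G,G')\le C(G_0)\,\mathrm{TV}(P_G,P_{G'})$ for all $G,G'$ in a neighbourhood of $G_0$. When $G'=G_0$, one may take $p=2(k-k_0)+2$.

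**Theorem 3.** Fix $d$, and let $G_0$ have exactly $k_0<k$ atoms, all interior to $\Theta$. On every sufficiently small fixed neighbourhood of $G_0$, the minimax $W_1$ risk is of order $n^{-1/(8(k-k_0)+4)}$. One estimator attains this rate for all $G_0$.

If $\Theta$ is further restricted by $I+A\succeq\lambda I$ with $0<\lambda<1$, the maximum likelihood estimator attains these local rates and the global rate $n^{-1/(8k-4)}$, with $n/\log n$ in place of $n$. Constants in this theorem may depend on $d,\lambda,G_0$ and the neighbourhood.

The constants are not explicit in $k$, and we make no claim of computational efficiency.

### 1.2 Previous work

Sharp rates for general $k$ were known when the components share a covariance.

- For known variance and $d=1$, the local rate is $n^{-1/(4(k-k_0)+2)}$ (Heinrich and Kahn [HK]; see also Wu and Yang [WY]).
- For known covariance in dimension $d$, the global rate is $(d/n)^{1/4}+n^{-1/(4k-2)}$ (Doss, Wu, Yang and Zhou [DWYZ]).
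- For an unknown common covariance, the rate for the means is $(d/n)^{1/(4k)}$ ([WY] for $d=1$, Bui [Bu] in general).

For unequal covariances, polynomial sample bounds were proved in [KMV, MV, BS]. Sharp worst-case exponents were known only for $k=2$.

- With weights bounded below, Hardt and Price [HP] obtained sample complexity $\varepsilon^{-12}$ for $d=1$. For two comparable covariances in dimension $d$, they recover the components in total variation from $\tilde O(d^6/\varepsilon^{12})$ samples. For general $k$ they proved the lower bound $\varepsilon^{-(6k-2)}$ in their parameter distance.
- Manole and Ho [MH] studied uniform rates for maximum likelihood when $k=2$, $d=1$ and the weights are known. They raised the case $k>2$.
- Ho and Nguyen [HN] obtained pointwise rates in terms of a polynomial system. Zhang and Zhang [ZZ] solved that system, which gives the pointwise exponent $1/(4(k-k_0+1))$. These results need a lower bound on the fitted weights when $k-k_0\ge3$. Theorem 2(b) gives the underlying inequality without that bound.

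The uniform minimax rate is listed as open in [NW, §3.4] and [ZZ, §5]. Theorems 1 and 3 determine it, together with its dependence on the dimension. For $k\ge3$ they are new even when $d=1$, and the true exponent $8k-4$ exceeds the exponent $6k-2$ suggested by counting parameters.

### 1.3 Outline

Section 2 proves the one-dimensional inequalities. Sections 3 and 4 deduce Theorem 2 and the upper bounds in fixed dimension.

For growing $d$ we follow the two-stage plan of [DWYZ]. A pilot estimate locates the atoms near a space of bounded dimension (Section 5). The new difficulty is that covariance differences can be spread over many directions, so that projection on a unit vector misses them. Section 6 constructs a long vector that detects these differences while keeping the moment errors small. Section 7 proves the lower bounds.

## 2. One dimension

In this section a point is $\theta=(m,v)\in\mathbb R^2$. Put $q_\theta(t)=mt+vt^2/2$ and $\rho(\theta,\theta')=\max\{|m-m'|,|v-v'|^{1/2}\}$. Let $\nu$ be a real signed measure on a set $X\subset[-R,R]^2$ of at most $N$ points. Define
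$$F_\nu(t)=\int e^{q_\theta(t)}d\nu=\sum_{l\ge0}c_l(\nu)t^l,\qquad \mathfrak m(\nu)=\max_{l\le2N-2}|c_l(\nu)|.$$
Write $\|F\|_r=\sup\{|F(t)|:t\in\mathbb C,\ |t|\le r\}$. Constants in this section depend on $N$ and $R$.

We use three classical facts.

- The functions $e^{q_\theta}$ are linearly independent over the polynomials.
- A nonzero real Schwartz function with vanishing moments of orders $0,\dots,j$ has at least $j+1$ sign changes.
- Gaussian convolution does not increase the number of sign changes [Ka].

Part (i) of the next lemma, and the argument, are from [KMV, Proposition 7].

**Lemma 2.1.** (i) A real linear combination of $N$ Gaussian densities has at most $2N-2$ sign changes. (ii) A real linear combination of $N$ Gaussian densities and their first derivatives has at most $2N-1$.

*Proof.* We induct on $N$, the case $N=1$ being clear. A strict alternation of signs survives small perturbations, so we may assume distinct variances and nonzero coefficients.

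Deconvolving by the smallest variance leaves $g+\alpha\delta_m$ in (i), and $g+\alpha\delta_m+\beta\delta_m'$ in (ii). Here $g$ is a function of the same type with $N-1$ terms. Perturbing $m$, assume $g(m)\ne0$.

Approximate the singular part by one tall narrow rectangular bump in (i), and by two adjacent such bumps of opposite signs in (ii). Since $g$ has constant sign near $m$, this adds at most two sign changes. Convolve back and pass to the limit. ∎

**Lemma 2.2.** $\|F_\nu\|_1\lesssim\mathfrak m(\nu)\lesssim\sup_{s\in[-1,1]}|F_\nu(is)|$.

*Proof.* We first show that, for some $L_0$,
$$|F_\nu(t)|\le Ce^{C|t|^2}\max_{l\le L_0}|c_l(\nu)|\qquad(t\in\mathbb C).\tag{1}$$
This is a Bautin ideal argument, as in [FY]. Regard $c_l$ as a polynomial in $x=(a_j,m_j,v_j)_{j\le N}$, where the $a_j$ are the weights. By homogeneity, assume $|a_j|\le1$.

The ideal generated by all the $c_l$ is generated by finitely many, say $c_0,\dots,c_{L_0}$. Let $(g_i)$ be a monic lexicographic Gröbner basis of this ideal. For a polynomial $f=\sum f_\alpha x^\alpha$ put $|f|_r=\sum|f_\alpha|r^\alpha$. Choose radii $r_1\gg r_2\gg\dots\ge\max(1,R)$ so that the leading monomial of each $g_i$ has at least twice the norm of the rest of $g_i$.

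Each step of the division algorithm then lowers the norm of the dividend by at least half the norm of the term added to the quotient. Hence $c_l=\sum_i h_{l,i}g_i$ with $\sum_i|h_{l,i}|_r\le2|c_l|_r$. Therefore
$$|c_l(x)|\le2|c_l|_r\max_i|g_i(x)|\lesssim|c_l|_r\max_{j\le L_0}|c_j(x)|.$$
Since $\sum_l|c_l|_r|t|^l\le Nr_1e^{r_1|t|+r_1|t|^2/2}$, (1) follows.

Normalize so that $\max_{l\le L_0}|c_l|=1$. By (1) and Montel's theorem, the normalized functions have compact closure under locally uniform convergence. This closure does not contain $0$, so none of its members vanishes on $i[-1,1]$. By compactness, it remains to show that none is $O(t^{2N-1})$ at the origin.

Suppose $F_{\nu_n}\to F=O(t^{2N-1})$. Fix $v_0>2C+R$. Then $F_{\nu_n}(is)e^{-v_0s^2/2}$ is the Fourier transform of a combination $f_n$ of $N$ Gaussian densities. By (1), $f_n$ converges uniformly to the function $f$ with transform $F(is)e^{-v_0s^2/2}$.

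The function $f$ is real and nonzero, and it is Schwartz by Cauchy's estimates. Its moments vanish through order $2N-2$. So $f$, and hence $f_n$ for large $n$, has at least $2N-1$ sign changes. This contradicts Lemma 2.1. ∎

**Lemma 2.3.** If $S\subset X$ and $\rho(S,X\setminus S)\ge1$, then $\|F_{\nu|S}\|_1\lesssim\|F_\nu\|_1$.

*Proof.* Suppose the ratio is unbounded along a sequence. Pass to a subsequence along which all atoms converge, and group the atoms by their distinct limits $\xi_i$. Then $S$ is a union of groups. Write $F_\nu=\sum_ie^{q_{\xi_i}}F_i$ and normalize so that $\max_i\|F_i\|_1=1$.

The atoms of $F_i$ lie within $\rho$-distance $\tau\to0$ of the origin. Lemma 2.2 applied to $F_i(t/\tau)$ gives $\|F_i\|_{1/\tau}\lesssim\tau^{-(2N-2)}$. So the $l$-th Taylor coefficient of $F_i$ is $O(\tau^{l-2N+2})$, uniformly in $l$.

Along a further subsequence the $F_i$ therefore converge, uniformly on the unit disc, to polynomials $p_i$ that are not all zero. Thus $F_\nu\to\sum p_ie^{q_{\xi_i}}\ne0$, while $F_{\nu|S}$ stays bounded. This is a contradiction. ∎

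The next argument descends a tree of clusters, a device used in [HK].

**Proposition 2.4.** Let $0<\tau'\le\tau\le1$ and $S'\subset S\subset X$. Suppose $\rho(S,X\setminus S)\ge\tau$ and $\rho(S',S\setminus S')\ge\tau'$. Then
$$|\nu(S')|\lesssim\mathfrak m(\nu)\,\tau^{-(2N-2)}(\tau/\tau')^{2|S|-2}.$$

*Proof.* Link two points when their $\rho$-distance is less than $\tau$, and call the resulting classes $\tau$-components. Choose a point $\theta_C$ in each component $C$ and set
$$[\nu]_\tau=\max_C\|e^{-q_{\theta_C}}F_{\nu|C}\|_{1/\tau}.$$
Components have diameter at most $N\tau$, so the choice of $\theta_C$ affects this only by a bounded factor. We claim that
$$[\nu]_{\tau'}\lesssim(\tau/\tau')^{2N-2}[\nu]_\tau.\tag{2}$$
The partition changes fewer than $N$ times, so it suffices to treat the case where it is constant on $(\tau',\tau]$. Each $\tau$-component $C$ then has diameter at most $N\tau'$. Hence $\tilde F(t)=(e^{-q_{\theta_C}}F_{\nu|C})(t/\tau')$ has its atoms in a bounded box. Lemma 2.2 and Cauchy's estimate give
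$$\|\tilde F\|_1\lesssim(\tau/\tau')^{2N-2}\|\tilde F\|_{\tau'/\tau}\le(\tau/\tau')^{2N-2}[\nu]_\tau.$$
Lemma 2.3 bounds the contribution of each $\tau'$-component of $C$ by $O(\|\tilde F\|_1)$. This proves (2).

Lemmas 2.2 and 2.3 give $[\nu]_1\lesssim\mathfrak m(\nu)$. Since $S$ is a union of $\tau$-components, (2) gives $[\nu|S]_\tau\lesssim\tau^{-(2N-2)}\mathfrak m(\nu)$. Now apply (2) to $\nu|S$, with $|S|$ in place of $N$. Evaluation at $t=0$ gives $|\nu(S')|\le N[\nu|S]_{\tau'}$, which completes the proof. ∎

**Proposition 2.5.** Let $\nu=H-H'$, where $H,H'$ are probability measures on $X$.

(a) Suppose that, for some $\tau\le1$, every $\tau$-component has at most $N'$ points, where $N'\ge2$. Then $\mathsf W_{2N'-2}^{2N'-2}(H,H')\le C_\tau\mathfrak m(\nu)$. In particular one may always take $N'=N$ and $\tau=1$.

(b) Let $N=2k$, and let $w$ be the $W_1$ distance between the $m$-marginals of $H$ and $H'$. For the metric $|m-m'|+|v-v'|$,
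$$W_1(H,H')\lesssim w+\mathfrak m(\nu)^{1/(3k-2)}.$$

*Proof.* Let $(\mathcal P_\eta)_{0<\eta\le1}$ be partitions of $X$ that start from singletons, coarsen as $\eta$ grows, and have cells of diameter $O(\eta)$. Match as much mass as possible inside cells, from fine to coarse, and then match the rest. After level $\eta$ the unmatched mass is $\frac12\sum_{C\in\mathcal P_\eta}|\nu(C)|$. There are at most $N$ distinct levels, so the transport cost of order $p$ is at most a constant times
$$\sup_{\eta\le1}\ \max_{C\in\mathcal P_\eta}\eta^p|\nu(C)|.\tag{3}$$

For (a), use the $\eta$-components. Proposition 2.4 gives $|\nu(C)|\le C_\tau\mathfrak m(\nu)\eta^{-(2N'-2)}$.

For (b), use the cells $I\cap J$, where $I$ is a class for the links $|m-m'|<\eta$ and $J$ is a class for the links $|v-v'|<\eta$. If $|J|\le k$, apply Proposition 2.4 with $S=J$, $S'=I\cap J$, $\tau=\sqrt\eta$ and $\tau'=\eta$. This gives
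$$|\nu(I\cap J)|\lesssim\min\{1,\ \mathfrak m(\nu)\eta^{-(2k-1)-(k-1)}\}\le\mathfrak m(\nu)^{1/(3k-2)}/\eta.$$
At most one class $J$ has more than $k$ points. For that class, subtract the other cells from $I$ and use $|\nu(I)|\le w/\eta$. Then apply (3). ∎

## 3. Proof of Theorem 2

**Lemma 3.1.** Let $p_1,\dots,p_J$ be polynomials of degree at most two on a compact convex set $\mathcal K$. Some $x\in\mathcal K$ satisfies $|p_i(x)|\ge c_J\sup_{\mathcal K}|p_i|$ for all $i$, where $c_J>0$ depends only on $J$.

*Proof.* Discard the $p_i$ that vanish on $\mathcal K$ and normalize the others to have supremum one. Choose a maximizer of each $|p_i|$, and parametrize the convex hull of these points by the standard simplex. A product of nonzero polynomials on the simplex is nonzero. By compactness, $\sup\prod_i|p_i|\ge c_J$. Each factor is at most one. ∎

From now on $L=4k-2$. For $z\in\mathbb R^d$, put $\theta(z)=(\mu\cdot z,\,z^\top Az)$, and let $G_z$ be the image of $G$ under this map. For a signed measure $\nu$ on $\Theta$, define homogeneous polynomials $M_l^\nu$ by
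$$\int e^{t\mu\cdot z+t^2z^\top Az/2}d\nu=\sum_lt^lM_l^\nu(z).$$
Thus $M_l^\nu(z)=c_l(\nu_z)$. Set
$$\mathfrak D(G,G')=\max_{l\le L}\sup_{|z|\le1}|M_l^{G-G'}(z)|.$$

By Lemma 3.1, some $z$ in the unit ball satisfies $\rho(\theta(z),\theta'(z))\gtrsim\rho(\theta,\theta')$ for all atoms $\theta,\theta'$ of $G$ and $G'$. Couplings of $G_z,G'_z$ lift to couplings of $G,G'$. Proposition 2.5(a) therefore gives the first inequality in
$$\mathsf W_L^L(G,G')\lesssim\mathfrak D(G,G')\lesssim\mathrm{TV}(P_G,P_{G'}).\tag{4}$$
The second follows from Lemma 2.2, because $F_{(G-G')_z}(is)e^{-s^2|z|^2/2}$ is the difference of the two characteristic functions at $sz$. This proves (a).

For (b), let the atoms of $G_0$ be $3\sigma$-separated in $\rho$. Every $G$ close enough to $G_0$ has an atom within $\sigma$ of each of them. These $k_0$ atoms remain $c\sigma$-separated after projection.

For $\tau$ a small multiple of $\sigma$, a $\tau$-component therefore contains at most $k-k_0+1$ atoms of each of $G_z$ and $G'_z$. If $G'=G_0$, it contains at most one atom of $G'_z$. Proposition 2.5(a) gives
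$$\mathsf W_p^p(G,G')\le C(G_0)\,\mathfrak D(G,G')\tag{5}$$
with the stated values of $p$. Combine this with (4). ∎

## 4. Estimating the moment polynomials

Write a polynomial as $f(z)=\sum_j\langle f_j,z^{\otimes j}\rangle$ with symmetric tensors $f_j$, and put $\|f\|^2=\sum_j\|f_j\|_F^2$. Let $\mathcal H$ be the resulting Hilbert space of polynomials of degree at most $L$. With $\Phi(z)=(z^{\otimes j})_{j\le L}$, we have $f(z)=\langle f,\Phi(z)\rangle$. The following bounds do not depend on $d$.

- In bounded degree, $\|fg\|\lesssim\|f\|\|g\|$. Hence $\|M_l^G\|\lesssim1$ for $l\le2L$.
- We have $\sum_{a,b}\|\partial_a\partial_bf\|^2\lesssim\|f\|^2$. Also $\|f\circ\pi\|\le\|f\|$ for every orthogonal projection $\pi$.
- Let $g\sim N(0,B)$ with $\|B\|_F\lesssim1$. Wick's formula gives $\|\mathbb Eg^{\otimes j}\|_F\lesssim1$ for $j\le2L$. So the operator $\mathsf H_Bf=\mathbb Ef(\cdot+g)$ has bounded norm on $\mathcal H$, and $\mathbb E\Phi(g)\Phi(g)^\top$ has bounded Hilbert–Schmidt norm.

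Call $\mathcal T\subset\mathcal H$ a *$p$-family*, for $p\ge1$, if it lies in the image of a polynomial map $\mathbb R^p\to\mathcal H$ of degree $O(1)$. The next lemma is the median-of-means method with a VC bound, as in [De].

**Lemma 4.1.** Suppose we are given $O(1)$ sets $\mathcal T_i$, where $\mathcal T_i$ is a $p_i$-family. There is an estimator $\hat G\in\mathcal G$ with the following property. For every $G\in\mathcal G$ there is a random variable $\kappa\ge1$ with $\mathbb E\kappa\lesssim1$ such that
$$|\langle T,M_l^{\hat G-G}\rangle|\le\kappa\sqrt{p_i/n}\,\|T\|\qquad\text{for all }i,\ T\in\mathcal T_i,\ l\le L.$$

*Proof.* Define $Y_l(x)\in\mathcal H$ by $e^{tx\cdot z-t^2|z|^2/2}=\sum_lt^lY_l(x)(z)$. For $X\sim P_G$ we have $\mathbb EY_l(X)=M_l^G$.

Moreover, $\mathbb E[Y_l(X)(z)\,Y_l(X)(w)]$ is the part of bidegree $(l,l)$ of $e^{z\cdot w}\sum_jM_j^G(z+w)$. So $\mathbb E\langle T,Y_l(X)\rangle^2$ is a bounded combination of the terms $\langle T_l\otimes_jT_l,M^G_{2l-2j}\rangle$, where $\otimes_j$ contracts $j$ indices. It is therefore $O(\|T\|^2)$.

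For an integer $t\ge1$, let $b=C_0tp_i$, with $C_0$ a large integer. If $b\le n$, form $b$ blocks of $\lfloor n/b\rfloor$ samples. Call $G'\in\mathcal G$ *$t$-feasible* if, for all such $i$, all $T\in\mathcal T_i$ and all $l\le L$, the number $\langle T,M_l^{G'}\rangle$ is within $C_1\sqrt{tp_i/n}\,\|T\|$ of the median of the block means of $\langle T,Y_l\rangle$.

For $C_1$ large, Chebyshev's inequality shows that a given block mean deviates this much from its expectation with probability at most $1/4$. The half-spaces with normals in $\mathcal T_i$ are defined by a polynomial of bounded degree in $p_i+1$ parameters, so they have VC dimension $O(p_i)$ [GJ].

By the VC inequality [Ve, §8.3] and bounded differences, the empirical frequencies of these half-spaces over the blocks are uniformly within $O(\sqrt{(p_i+t)/b})<1/4$ of their probabilities, except with probability $e^{-t}$. Hence $G$ is $t$-feasible with probability $1-O(e^{-t})$.

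Let $t(G')$ be the least $t$ such that $G'$ is $t'$-feasible for all $t'\ge t$, and let $\hat G$ minimize $t(\cdot)$. The conditions are semialgebraic, so the choice can be made measurably. Both $G$ and $\hat G$ are $t(G)$-feasible, and $t(G)$ has an exponential tail. Take $\kappa=C\sqrt{t(G)}$. For families with $b>n$ the conclusion follows from $\|M_l^{\hat G-G}\|\lesssim1$. ∎

**Lemma 4.2.** Let $\pi$ be the orthogonal projection onto a subspace $U$ of dimension at most $r$, where $r\ge1$. There is an $O(r^2)$-family $\mathcal Q_U$ containing $(\mathsf H_BM_l^{G-G'})\circ\pi$ for all $B\succeq0$, $G,G'\in\mathcal G$ and $l\le L$.

*Proof.* For $g\sim N(0,B)$ and small $t$, Gaussian integration gives
$$\mathbb E\,e^{t\mu\cdot(z+g)+t^2(z+g)^\top A(z+g)/2}=\exp\sum_{j\ge1}t^jQ_j(z),$$
where each $Q_j$ has degree at most two. The coefficient of $t^l$ is a universal polynomial in $Q_1,\dots,Q_l$. Take as parameters the $2k$ weights and the coefficients of the $Q_j|_U$, $j\le L$, for each atom. Discard terms of degree above $L$. ∎

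Call $\{\Phi(z):z\in\mathbb R^d\}$ and $\mathcal Q_{\mathbb R^d}$ the *basic families*. The second contains $M_l^{\hat G-G}$ itself. So Lemma 4.1 for these families gives
$$\mathfrak D(\hat G,G)\lesssim\kappa\sqrt{d/n},\qquad\|M_l^{\hat G-G}\|\lesssim\kappa d/\sqrt n.\tag{6}$$

**Upper bounds in Theorem 3.** For fixed $d$ we have $W_1\lesssim\mathsf W_p$. Let $G$ be close to $G_0$, let $p=4(k-k_0)+2$, and let $G'\in\mathcal G$ be arbitrary. We claim that $W_1(G,G')\lesssim\mathfrak D(G,G')^{1/p}$. If $\mathfrak D(G,G')$ is below a small constant, (4) puts $G'$ near $G_0$ and (5) applies. Otherwise the claim holds because $W_1$ is bounded. Now (6) gives the rate $n^{-1/(2p)}$.

When $I+A\succeq\lambda I$, the model has Hellinger bracketing entropy $O(\log(1/\epsilon))$. By [vdG, Theorem 7.4], the maximum likelihood estimator has expected Hellinger error $O(\sqrt{\log n/n})$, uniformly in $G$. Its local and global rates follow from the claim and (4). ∎

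## 5. The pilot spaces

**Proposition 5.1.** From $\tilde G\in\mathcal G$ and an integer $m\ge2k$ one can construct a subspace $V\subset\mathbb R^d$ and a space $\mathcal E$ of symmetric matrices, both of dimension $O(1)$, with the following property. Put $e(\theta)=\mathrm{dist}(\mu,V)+\mathrm{dist}_F(A,\mathcal E)$. If $G\in\mathcal G$ satisfies $\mathfrak D(G,\tilde G)\lesssim\varepsilon^{2k}$ and $\|M_4^{G-\tilde G}\|\lesssim\varepsilon^2$, then
$$\int e\,dG\lesssim\varepsilon+\exp(-cm)+\sqrt m\,\varepsilon^{2k/(2k-1)}.$$

Let $\mathcal A$ be the span of the matrices in the atoms of $\tilde G$, so that $\dim\mathcal A\le k$. Write $A|_U$ for the restriction of a quadratic form to a subspace $U$. Vectors $g,g'$ are *$\mathcal C$-orthogonal* if $g\cdot g'=0$ and $g^\top Ag'=0$ for all $A\in\mathcal C$.

**Lemma 5.2.** Let $\mathcal C\supset\mathcal A$ be a space of symmetric matrices of dimension at most $2k$, and let $U\subset\mathbb R^d$ be a subspace. There are unit vectors $g_1,\dots,g_p\in U$ with $p\le k$, and a subspace $U'$ of codimension at most $k(2k+1)$ in $U$, all mutually $\mathcal C$-orthogonal, such that
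$$\|A|_{U'}\|_{\rm op}\le2^k\max_a|g_a^\top Ag_a|\qquad(A\in\mathcal A).$$
An empty maximum is read as zero.

*Proof.* We use elimination with complete pivoting. Start with $U_1=U$ and $\mathcal A_1=\mathcal A$. Choose a unit vector $g_a\in U_a$ and a matrix $E_a\in\mathcal A_a$ with $\|E_a\|_F=1$ to maximize $|g_a^\top E_ag_a|$. Put
$$\mathcal A_{a+1}=\{A\in\mathcal A_a:g_a^\top Ag_a=0\},\qquad U_{a+1}=U_a\cap g_a^\perp\cap(\mathcal Cg_a)^\perp.$$
Stop as soon as every form in $\mathcal A_{p+1}$ vanishes on $U_{p+1}$, and set $U'=U_{p+1}$.

Let $A\in\mathcal A$ and $h=\max_a|g_a^\top Ag_a|$. Write $A=xE_1+A'$ with $A'\in\mathcal A_2$. Maximality gives $\|xE_1|_{U_1}\|_{\rm op}=|g_1^\top Ag_1|\le h$. Hence $\max_a|g_a^\top A'g_a|\le2h$. Iterating gives $\|A|_{U'}\|_{\rm op}\le h(1+2+\dots+2^{p-1})$. ∎

**Lemma 5.3.** For each $j\ge1$ there is a subspace $V_j$ of dimension $O(j)$, depending only on $\mathcal A$, such that
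$$\|A|_{V_j^\perp}\|_{\rm op}\le2^k\|A|_U\|_{\rm op}$$
for all $A\in\mathcal A$ and all subspaces $U$ of codimension at most $j$.

*Proof.* Apply Lemma 5.2 with $\mathcal C=\mathcal A$ a total of $2j+1$ times. Start from $\mathbb R^d$ and work each time inside the previous $U'$. Let $V_j^\perp$ be the last subspace.

Suppose $\lambda=\|A|_{V_j^\perp}\|_{\rm op}>0$. Each round supplies a unit vector $g$ with $|g^\top Ag|\ge2^{-k}\lambda$. These vectors are $\mathcal A$-orthogonal, and $j+1$ of the values have the same sign. The same bound thus holds for every unit vector in the span of those $j+1$ vectors. This span meets $U$ nontrivially. ∎

*Proof of Proposition 5.1.* Write $G=\sum_jw_j\delta_{(\mu_j,A_j)}$. Let $\mathcal C$ be the span of the matrices of $G$ and $\tilde G$.

**Means.** Let $j_0=4k+1+k(2k+1)$. Let $V$ be spanned by $V_{j_0}$ and the means of $\tilde G$.

Fix a unit vector $u\perp V$. Apply Lemma 5.2 in the orthogonal complement of $u$, of $\mathcal Cu$, and of all the means of $G$ and $\tilde G$. The resulting $U'$ has codimension at most $j_0$ in $\mathbb R^d$. By Lemma 5.3, $|u^\top Au|\le4^k\max_a|g_a^\top Ag_a|$ for all $A\in\mathcal A$. By duality there is $y^*$ with $\|y^*\|_1\le4^k$ and
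$$u^\top Au+\sum_ay_a^*\,g_a^\top Ag_a=0\qquad(A\in\mathcal A).$$

Consider the maps
$$\psi_y(\mu,A)=\Big(\mu\cdot u,\ u^\top Au+\sum_ay_a\,g_a^\top Ag_a\Big).$$
For $y\in[0,1]^p$, the map $\psi_y$ agrees on all atoms with $\theta\mapsto\theta(u+\sum_a\sqrt{y_a}\,g_a)$. For $l\le L$, the coefficient $c_l$ of the image of $G-\tilde G$ under $\psi_y$ is therefore $O(\varepsilon^{2k})$ on this cube. It is a polynomial of bounded degree in $y$, so it is also $O(\varepsilon^{2k})$ at $y^*$.

The image of $\tilde G$ under $\psi_{y^*}$ is $\delta_{(0,0)}$. Proposition 2.5(a) with $N=k+1$ gives $\int|\mu\cdot u|^{2k}dG\lesssim\varepsilon^{2k}$. Taking $u$ along the component of $\mu_j$ orthogonal to $V$ gives $w_j\,\mathrm{dist}(\mu_j,V)\lesssim\varepsilon$.

**Covariances on a subspace of small codimension.** Let $U$ be orthogonal to all the means of $G$ and $\tilde G$, and put
$$T_U=\int A|_U\otimes A|_U\,d(G-\tilde G).$$
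On $U$ we have $M_4^{G-\tilde G}(z)=\frac18\int(z^\top Az)^2d(G-\tilde G)$. So the symmetrization of $T_U$ has norm $O(\varepsilon^2)$.

Write $T_U=\sum_{i\le2k}\lambda_iE_i\otimes E_i$, with orthonormal symmetric matrices $E_i$ and with $|\lambda_1|$ largest. Then
$$\langle\mathrm{Sym}\,T_U,E_1\otimes E_1\rangle=\tfrac13\lambda_1+\tfrac23\sum_i\lambda_i\,\mathrm{tr}(E_iE_1E_iE_1),$$
and each trace is at most $\|E_1\|_{\rm op}^2$ in absolute value. There are two cases.

- If $\|E_1\|_{\rm op}^2\le1/(8k)$, the right side has absolute value at least $|\lambda_1|/6$. Hence $\|T_U\|_F\lesssim\varepsilon^2$.
- Otherwise, let $x$ be a unit eigenvector of $E_1$ for an eigenvalue of largest modulus. Then $\|T_U(x,x,\cdot,\cdot)\|_F^2\ge\lambda_1^2/(8k)\ge\|T_U\|_F^2/(16k^2)$. Replacing $U$ by $U\cap x^\perp$ multiplies $\|T_U\|_F^2$ by at most $1-1/(16k^2)$.

Start from the complement of the means and repeat at most $m$ times. We obtain $U$ of codimension at most $2m$ with $\|T_U\|_F\lesssim\varepsilon^2+\exp(-2cm)$.

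Put $f_j=\mathrm{dist}_F(A_j|_U,\mathcal A|_U)$. For a unit matrix $E$ on $U$ orthogonal to $\mathcal A|_U$, we have $\sum_jw_j\langle A_j|_U,E\rangle^2=\langle T_U,E\otimes E\rangle$. Hence
$$w_jf_j\lesssim\varepsilon+\exp(-cm).\tag{7}$$

**Covariances on the whole space.** Let $\Pi$ be the orthogonal projection onto $V_{3m}^\perp$, and set $\mathcal E=\mathcal A+\Pi\mathcal A\Pi$. Its dimension is at most $2k$.

Fix $j$. Let $\tilde A$ be the matrix of $\tilde G$ nearest to $A_j$ in operator norm. Put $X=A_j-\tilde A$ and $s_j=\|X\|_{\rm op}$. By (4), $w_js_j^{2k-1}\lesssim\varepsilon^{2k}$, so
$$w_js_j\lesssim\varepsilon^{2k/(2k-1)}.\tag{8}$$

Choose $D\in\mathcal A$ with $\|(X-D)|_U\|_F=f_j$. Remove from $U$ the $m$ eigenvectors of $(X-D)|_U$ whose eigenvalues have largest modulus. On the remaining subspace, which has codimension at most $3m$, the operator norm of $D$ is at most $s_j+f_j/\sqrt m$. By Lemma 5.3, the matrix $Y=X-\Pi D\Pi$ satisfies $\|Y\|_{\rm op}\lesssim s_j+f_j/\sqrt m$.

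On $U\cap V_{3m}^\perp$, which has codimension $O(m)$, the form $Y$ agrees with $X-D$. The remaining $O(m)$ rows and columns of $Y$ each have length at most $\|Y\|_{\rm op}$. Thus
$$\mathrm{dist}_F(A_j,\mathcal E)\le\|Y\|_F\lesssim f_j+\sqrt m\,s_j.$$
Combine this with (7) and (8). ∎

## 6. The upper bound in Theorem 1

Put $\varepsilon_0=(d^2/n)^{1/4}+n^{-1/(8k-4)}$. The loss is bounded, so we may assume $\varepsilon_0\le1/2$.

### 6.1 The estimator

On the first half of the sample, apply Lemma 4.1 with the basic families to obtain $\tilde G$. Construct $V$ and $\mathcal E$ by Proposition 5.1, with $m\asymp\log(1/\varepsilon_0)$ large enough that $\exp(-cm)\le\varepsilon_0$.

Let $\mathcal K$ be the convex hull of $0$ and of the positive and negative parts of the matrices in an orthonormal basis of $\mathcal E$. Its elements are positive semidefinite with Frobenius norm at most one. For $D\in\mathcal E$ we have $\sup_{B\in\mathcal K}|\langle D,B\rangle|\gtrsim\|D\|_F$. By Lemma 3.1, a sufficiently fine net $\mathcal N\subset\mathcal K$ of size $O(1)$ has the following property. For any $4k^2$ matrices $D\in\mathcal E$, one $B\in\mathcal N$ satisfies
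$$|\langle D,B\rangle|\gtrsim\|D\|_F\quad\text{for all of them.}\tag{9}$$

Put $S=2k-2$ and $r_s=\lceil r_0d^{s/S}\rceil$ for $0\le s\le S$. Here $r_0$ is a large integer, depending only on $k$, which is fixed in §6.5. For each $B\in\mathcal N$ define the following objects.

- Order the eigenvalues of $B$ decreasingly and write $B=B_0+\dots+B_S$. The matrix $B_0$ carries the first $r_0$ eigenvalues, and $B_s$ carries those with index in $(r_{s-1},r_s]$. Then $\|B_s\|_{\rm op}\le r_{s-1}^{-1/2}$ for $s\ge1$.
- Let $U_s=V+\mathrm{range}(B_0+\dots+B_s)$, with orthogonal projection $\pi_s$. Its dimension is $O(r_s)$.
- For $t\in(s-1,s]$, which we call stage $s$, put $B(t)=B_s$. Let $C_t=\int_t^SB(\tau)\,d\tau$, so that $C_0=B-B_0$. In stage $s$ put $\Lambda_tf=(\mathsf H_{C_t}f)\circ\pi_s$.
- Let $\gamma_t\sim N(0,\pi_0+C_0-C_t)$ and $K=\int_0^S\mathbb E\Phi(\gamma_t)\Phi(\gamma_t)^\top dt$. Then $\|K\|_{\rm HS}\lesssim1$. Let $\Pi_s$ be the spectral projection of $K$ for the eigenvalues that are at least $r_s^{-1/2}$.

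Identify linear functionals on $\mathcal H$ with elements of $\mathcal H$. The estimator $\hat G$ is given by Lemma 4.1 on the second half of the sample. We use the basic families and, for all $B\in\mathcal N$ and $1\le s\le S$, the following families.

| | Functionals of $f$ | Parameters | Their number |
|---|---|---|---|
| (T1) | $f(u)$ and $(\mathsf H_{C_0}f)(u)$ | $u\in U_0$ | $O(1)$ |
| (T2) | $\langle Q,\Lambda_tf\rangle$ | $Q\in\mathcal Q_{U_s}$, $t\in(s-1,s]$ | $O(r_s^2)$ |
| (T3) | $\langle\partial_v^2\Lambda_tf,\Pi_s\Phi(z)\rangle$ | $v,z\in U_s$, $t\in(s-1,s]$ | $O(r_s)$ |

These families depend only on the first half of the sample, so Lemma 4.1 applies conditionally on it.

Let $\kappa$ be the larger of the two random variables from Lemma 4.1. Put $\delta=\kappa/\sqrt n$, $\varepsilon=\sqrt\kappa\,\varepsilon_0$ and $\Delta_l=M_l^{\hat G-G}$. We will prove that $W_1(\hat G,G)\lesssim\kappa\varepsilon_0$, and we may assume $\varepsilon\le1$.

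We have $d\delta\le\varepsilon^2$ and $\delta\le\varepsilon^{4k-2}$. Taking weighted geometric means gives
$$d^{1/2}\delta\le\varepsilon^{2k},\qquad d^{k/(4k-4)}\delta\le\varepsilon^{3k-2}.\tag{10}$$
By (6), Proposition 5.1 applies to both $G$ and $\hat G$. It gives
$$\int e\,dG+\int e\,d\hat G\lesssim\kappa\varepsilon_0.\tag{11}$$
From here on the data are fixed. The constructions below are used only in the analysis.

### 6.2 A starting direction

List the atoms of $G$ and $\hat G$ as $\theta_j=(\mu_j,A_j)$, $j\le2k$. Let $\bar\mu_j$ and $\bar A_j$ be their projections on $V$ and $\mathcal E$. Put $D_{ij}=\bar A_i-\bar A_j$, and choose $B\in\mathcal N$ satisfying (9) for all the $D_{ij}$.

Consider the ball $\{u\in U_0:|u|^2\le r_0\}$. If $B_0=\sum_ab_ax_ax_a^\top$ is a spectral decomposition, this ball contains the vectors $u=\sum_a\pm\sqrt{b_a}\,x_a$. Averaged over the signs, $u^\top Du+\langle D,C_0\rangle$ equals $\langle D,B\rangle$. The ball also contains the unit ball of $V$.

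Lemma 3.1 therefore gives a vector $u$ in the ball such that, for all $i,j$,
$$|u\cdot(\bar\mu_i-\bar\mu_j)|\ge c_1|\bar\mu_i-\bar\mu_j|,\qquad|u^\top D_{ij}u+\langle D_{ij},C_0\rangle|\ge c_1\|D_{ij}\|_F.\tag{12}$$
The constant $c_1>0$ does not depend on $r_0$.

### 6.3 A steered diffusion

We look for $z$ such that $\theta_j(z)$ is close to $(\mu_j\cdot u,\ u^\top A_ju+\langle A_j,C_0\rangle)$ and all $\Delta_l(z)$ are small. To find it, we run a diffusion from $u$ that moves almost orthogonally to the gradients of these functions. This idea is borrowed from the random walks of discrepancy theory [Ba, LM].

Consider the list of $J=L+1+4k$ polynomials $\Delta_l(z)$, $\mu_j\cdot z$ and $z^\top A_jz$. Let $\Gamma_t(z)$ be the matrix whose rows are $(B(t)^{1/2}\nabla\mathsf H_{C_t}f(z))^\top$, for $f$ in the list. Put
$$\sigma_t(z)=\delta^2\big(\delta^2I+\Gamma_t(z)^\top\Gamma_t(z)\big)^{-1}.$$
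Then $0\preceq\sigma_t\preceq I$, the rank of $I-\sigma_t^2$ is at most $J$, and $\|\Gamma_t\sigma_t\|_{\rm op}\le\delta/2$.

With $\beta$ a standard Brownian motion, solve
$$dZ_t=B(t)^{1/2}\sigma_t(Z_t)\,d\beta_t,\qquad Z_0=u.$$
The coefficients are bounded and smooth on each stage, so a solution exists on $[0,S]$ and has all moments. For $t\le s$ we have $Z_t\in U_s$.

For $f\in\mathcal H$ and $\tau\le S$, put $f_t=\mathsf H_{C_t-C_\tau}f$. Itô's formula gives
$$\begin{aligned}f(Z_\tau)=f_0(u)&+\int_0^\tau\nabla f_t(Z_t)^\top B(t)^{1/2}\sigma_t\,d\beta_t\\&-\frac12\int_0^\tau\mathrm{tr}\big[(I-\sigma_t^2)B(t)^{1/2}\nabla^2f_t(Z_t)B(t)^{1/2}\big]dt.\end{aligned}\tag{13}$$
If $f$ is in the list and $\tau=S$, the stochastic integral has $L^2$ norm $O(\delta)$.

**Lemma 6.1.** For all $f\in\mathcal H$ and $\tau\le S$, we have $\mathbb Ef(Z_\tau)^2\lesssim\langle f,Kf\rangle$.

*Proof.* Let $Y_t=u+\int_0^tB(t')^{1/2}d\beta_{t'}$. We first show, by induction on the degree of $f$, that $\mathbb Ef(Z_\tau)^2\lesssim\mathbb Ef(Y_\tau)^2$ for all $\tau$.

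In (13), the trace is at most $\sqrt J\,\|B(t)^{1/2}\nabla^2f_tB(t)^{1/2}\|_F$ in absolute value. By the induction hypothesis, applied entry by entry, we may replace $Z_t$ by $Y_t$ in the $L^2$ norms of this matrix and of $B(t)^{1/2}\nabla f_t$. The first two terms of (13) are then controlled by the identity
$$f_0(u)^2+\int_0^\tau\mathbb E|B(t)^{1/2}\nabla f_t(Y_t)|^2dt=\mathbb Ef(Y_\tau)^2.$$

For the third term, note that $\nabla^2f_t(Y_t)$ is a conditional expectation of $\nabla^2f(Y_\tau)$. Let $\ell_s$ be the length of $(s-1,s]\cap[0,\tau]$. By the inequalities of Minkowski and Jensen, the $L^2$ norm of the third term is at most a constant times
$$\sum_s\big(\mathbb E\|\ell_sB_s^{1/2}\nabla^2f(Y_\tau)B_s^{1/2}\|_F^2\big)^{1/2}.$$
Write $Y_\tau=u+\sum_s\sqrt{\ell_s}B_s^{1/2}\xi_s$ with independent standard Gaussian vectors $\xi_s$. The matrix in the sum is the Hessian of $f(Y_\tau)$ with respect to $\xi_s$. By Hermite expansion, its mean squared Frobenius norm is at most $L^2\,\mathbb Ef(Y_\tau)^2$. This completes the induction.

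Next, $U_0$ has bounded dimension and $|u|\lesssim1$. So for every $g$ we have $f(u+g)^2\lesssim\mathbb Ef(\xi+g)^2$, where $\xi\sim N(0,\pi_0)$. Hence $\mathbb Ef(Y_\tau)^2\lesssim\mathbb Ef(\gamma_\tau)^2$.

Finally, on each stage $t\mapsto\mathbb Ef(\gamma_t)^2$ is a nonnegative polynomial of bounded degree. Its maximum is at most a constant times its integral. ∎

### 6.4 The moment errors along the diffusion

Fix $l\le L$ and $t\in(s-1,s]$, and write $r=r_s$. We claim that
$$\mathbb E\|\nabla^2(\Lambda_t\Delta_l)(Z_t)\|_{\rm op}^2\lesssim\delta^2r^{3/2}.\tag{14}$$
Put $h_{ab}=\partial_a\partial_b\Lambda_t\Delta_l$. Split the Hessian at $z$ as $H'(z)+H''(z)$, where
$$H'_{ab}(z)=\langle h_{ab},\Pi_s\Phi(z)\rangle,\qquad H''_{ab}(z)=\big((I-\Pi_s)h_{ab}\big)(z).$$

The matrix $H'$ is supported on $U_s$. So (T3) gives $\|H'(Z_t)\|_{\rm op}\lesssim\delta\sqrt r\,\|\Pi_s\Phi(Z_t)\|$. Applying Lemma 6.1 to an orthonormal basis of the range of $\Pi_s$ gives
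$$\mathbb E\|\Pi_s\Phi(Z_t)\|^2\lesssim\mathrm{tr}(\Pi_sK)\le r^{1/2}\|K\|_{\rm HS}^2\lesssim r^{1/2}.$$

For $H''$, take $Q=\Lambda_t\Delta_l$ in (T2), as Lemma 4.2 allows. This gives $\|\Lambda_t\Delta_l\|\lesssim\delta r$. By Lemma 6.1 and the definition of $\Pi_s$,
$$\mathbb E\|H''(Z_t)\|_F^2\lesssim r^{-1/2}\sum_{a,b}\|h_{ab}\|^2\lesssim\delta^2r^{3/2}.$$
This proves (14).

Now apply (13) with $f=\Delta_l$ and $\tau=S$. The first term is $O(\delta)$ by (T1). In stage $s$, both $Z_t$ and the range of $B_s$ lie in $U_s$, so $f_t$ may be replaced by $\Lambda_t\Delta_l$ in the last term. By (14) and (10),
$$\mathbb E|\Delta_l(Z_S)|\lesssim\delta+\delta\sum_{s=1}^Sr_{s-1}^{-1/2}r_s^{3/4}\lesssim\delta\,d^{\frac14+\frac1{2S}}=\delta\,d^{\frac k{4k-4}}\le\varepsilon^{3k-2}.\tag{15}$$

### 6.5 Conclusion

By Markov's inequality, there is a path for which $z=Z_S$ satisfies $|\Delta_l(z)|\lesssim\varepsilon^{3k-2}$ for all $l\le L$, and for which the stochastic integrals of all polynomials in the list are $O(\delta)$.

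For this path, (13) gives $\mu_j\cdot z=\mu_j\cdot u+O(\delta)$. For $A=A_j$ or $A=A_i-A_j$ it also gives
$$|z^\top Az-u^\top Au-\langle A,C_0\rangle|\le JS\,r_0^{-1/2}\|A\|_F+O(\delta).$$
Fix $r_0$ so that $JS\,r_0^{-1/2}\le c_1/2$. The points $\theta_j(z)$ lie in a bounded box, and (12) yields
$$|\theta_i-\theta_j|\lesssim|\theta_i(z)-\theta_j(z)|+e(\theta_i)+e(\theta_j)+\delta.\tag{16}$$

By (T1), $|\Delta_l(u)|\lesssim\delta\le\varepsilon^L$. Proposition 2.5(a) gives $\mathsf W_L(G_u,\hat G_u)\lesssim\varepsilon$. The $m$-marginals of $G_z$ and $\hat G_z$ are therefore within $O(\varepsilon)$ in $W_1$. Proposition 2.5(b) now gives $W_1(G_z,\hat G_z)\lesssim\varepsilon$.

Lift an optimal coupling of $G_z,\hat G_z$ to the atoms $\theta_j$. By (16) and (11), $W_1(G,\hat G)\lesssim\kappa\varepsilon_0$. Taking the expectation over the data proves the upper bound in Theorem 1. ∎

## 7. Lower bounds

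Two centred scale mixtures with $k$ components can share $4k-3$ moments. Such a pair gives only the lower bound $n^{-1/(4k-2)}$ in $W_1$, because variances scale quadratically. We need a pair whose means differ. For $k=2$ such pairs go back to Pearson and are used in [HP]. We return to the notation of Section 2.

**Proposition 7.1.** For every $k\ge2$ there are $k$-atomic probability measures $H,H'$ on $\mathbb R^2$ with different $m$-marginals such that $F_{H-H'}(t)=O(t^{4k-2})$.

*Proof.* **The case $k=2$.** For $y\in(-1,1)$ and $b>0$, put $s=(1-y^2)/4$, $h=\sqrt{(1+3y^2)/6}$ and
$$H_y=\tfrac{1+y}2\,\delta_{(0,0)}+\tfrac{1-y}2\,\delta_{(b,\,(h-y)b^2)}.$$
The Bernoulli law with parameter $(1-y)/2$ has cumulants $s$, $sy$, $s(3y^2-1)/2$ and $sy(3y^2-2)$ of orders two to five. Substitute $bt+(h-y)b^2t^2/2$ in its cumulant generating function. The derivatives $\kappa_j$ of $\log F_{H_y}$ at zero are then
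$$\kappa_3=sb^3(3h-2y),\qquad\kappa_4=\tfrac12sb^4(6h^2-3y^2-1)=0,$$
$$\kappa_5=sb^5\big[15yh^2-5h(3y^2+1)+3y^3+3y\big].$$
Since $3h>2|y|$, we can choose $b=b(y)$ so that $\kappa_3=1$. Then $\kappa_5$ equals $s^{-2/3}(3h-2y)^{-5/3}$ times the bracket. At $y=\pm1$ the bracket equals $\pm16-20\sqrt{2/3}$, which is negative for both signs.

So $\kappa_5\to-\infty$ at both ends of $(-1,1)$, and two different values of $y$ give the same $\kappa_5$. Translate the two measures in $\mathbb R^2$ so that $\kappa_1=\kappa_2=0$. Their difference $\nu$ satisfies $F_\nu=O(t^6)$. Their $m$-marginals give different weights to the right-hand atom. By Lemma 2.2, $\nu$ cannot have fewer than four atoms, so it has two positive and two negative atoms.

**Adding an atom.** Suppose $\nu=\sum_{j\le N}a_j\delta_{\theta_j}$ has $N$ distinct atoms, a nonzero $m$-marginal, and
$$F_\nu=ct^{2N-2}+c't^{2N-1}+\cdots.$$
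By Lemma 2.2, $c\ne0$. Add an atom at $(m,1/\eta)$ with weight $\alpha\eta^{N-1}$. Modulo $t^{2N}$, its contribution is a polynomial in $\eta$, whose value at $\eta=0$ is
$$\frac{\alpha\,t^{2N-2}(1+mt)}{2^{N-1}(N-1)!}.$$

Consider the equations $c_0=\dots=c_{2N-1}=0$ in the $2N$ unknowns $(a_j,m_j)_{j<N}$, $\alpha$ and $m$. At $\eta=0$ they are solved by the original $(a_j,m_j)$, together with $\alpha=-2^{N-1}(N-1)!\,c$ and $m=c'/c$. The Jacobian there is block triangular. The block for $(\alpha,m)$ is invertible because $\alpha\ne0$.

A kernel vector of the other block gives a function $\sum_{j<N}(\alpha_j+\beta_jt)e^{q_{\theta_j}(t)}=O(t^{2N-2})$. After adding a constant to all the $v_j$, this is the Laplace transform of a function with vanishing moments through order $2N-3$. By Lemma 2.1(ii), that function has at most $2N-3$ sign changes. It is therefore zero, and all the $\alpha_j,\beta_j$ vanish.

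The implicit function theorem gives a solution for small $\eta>0$. The new measure has $N+1$ atoms, and its transform is $O(t^{2N})$. The old weights keep their signs, and the $m$-marginal stays nonzero.

The new weight has sign opposite to $c$. So does the new leading coefficient, which is $\alpha/(2^NN!\,\eta)+O(1)$. Successive added weights therefore alternate in sign. After $2k-4$ steps there are $k$ positive and $k$ negative atoms. The two parts have equal mass because $c_0=0$. Normalize them. ∎

**The term $n^{-1/(8k-4)}$.** Take $H,H'$ from Proposition 7.1, translated together so that all $v$-coordinates are positive. Let $p$ and $p'$ be the densities obtained by mixing $N(\epsilon m,1+\epsilon^2v)$ over $H$ and $H'$. Let $\phi$ be the standard normal density.

Each component density is at least $(1+\epsilon^2v)^{-1/2}e^{-m^2/(2v)}\phi$, so $p'\gtrsim\phi$. Cauchy's estimate at radius $\sqrt l$ gives $l!\,c_l(H-H')^2\le C^l$. By Hermite expansion, for small $\epsilon$,
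$$\chi^2(p\,\|\,p')\lesssim\int\frac{(p-p')^2}\phi=\sum_{l\ge4k-2}l!\,c_l(H-H')^2\epsilon^{2l}\lesssim\epsilon^{8k-4}.$$

The two mixing measures are at $W_1$ distance $\gtrsim\epsilon$, because the $m$-marginals of $H$ and $H'$ differ. Append $d-1$ independent standard normal coordinates. Le Cam's two-point bound with $\epsilon=cn^{-1/(8k-4)}$ gives the lower bound.

**The lower bound in Theorem 3.** Use Proposition 7.1 with $k'=k-k_0+1$ in place of $k$. Let $(\mu_0,A_0)$ be an atom of $G_0$ with weight $w$, and put $a=(I+A_0)^{1/2}e_1$. Replace this atom by $w$ times the image of $H$, or of $H'$, under
$$(m,v)\mapsto(\mu_0+\epsilon ma,\ A_0+\epsilon^2v\,aa^\top).$$
For small $\epsilon$ both measures lie in the given neighbourhood. By convexity and affine invariance, the $\chi^2$ divergence between the two mixtures is $O(\epsilon^{8k'-4})$. The $W_1$ distance is $\gtrsim\epsilon$, since $W_1$ depends only on the difference of the measures. Le Cam's bound gives the rate $n^{-1/(8(k-k_0)+4)}$. This completes the proof of Theorem 3. ∎

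**The term $(d^2/n)^{1/4}$.** For symmetric $A$ with $\|A\|_F=\epsilon\le\min(R,1/2)$, let $G_A=\frac12\delta_{(0,A)}+\frac12\delta_{(0,-A)}$. Gaussian integration gives
$$\chi^2(P_{G_A}\|N(0,I))=\tfrac12\det(I-A^2)^{-1/2}+\tfrac12\det(I+A^2)^{-1/2}-1=O(\epsilon^4).$$
Also $W_1(G_A,G_{A'})=\min_\pm\|A\pm A'\|_F$. For $d$ above an absolute constant, a volume argument gives $e^{cd^2}$ such matrices with all these distances at least $\epsilon/4$. Fano's inequality with $\epsilon=c\min\{1,(d^2/n)^{1/4}\}$ gives the lower bound. For bounded $d$, this term is dominated by $n^{-1/(8k-4)}$. This completes the proof of Theorem 1. ∎

## References

[Ba] N. Bansal, Constructive algorithms for discrepancy minimization, FOCS 2010.

[BS] M. Belkin and K. Sinha, Polynomial learning of distribution families, FOCS 2010.

[Bu] Q. D. Bui, Sharp dimension-dependent rates for Gaussian mixtures with an unknown common covariance, arXiv:2611.36146.

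[De] J. Depersin, Robust subgaussian estimation with VC-dimension, arXiv:2004.11734.

[DWYZ] N. Doss, Y. Wu, P. Yang and H. H. Zhou, Optimal estimation of high-dimensional Gaussian location mixtures, Ann. Statist. 51 (2023).

[FY] J.-P. Françoise and Y. Yomdin, Bernstein inequalities and applications to analytic geometry and differential equations, J. Funct. Anal. 146 (1997).

[GJ] P. Goldberg and M. Jerrum, Bounding the Vapnik–Chervonenkis dimension of concept classes parameterized by real numbers, Machine Learning 18 (1995).

[HK] P. Heinrich and J. Kahn, Strong identifiability and optimal minimax rates for finite mixture estimation, Ann. Statist. 46 (2018).

[HN] N. Ho and X. Nguyen, Convergence rates of parameter estimation for some weakly identifiable finite mixtures, Ann. Statist. 44 (2016).

[HP] M. Hardt and E. Price, Tight bounds for learning a mixture of two Gaussians, STOC 2015.

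[Ka] S. Karlin, *Total Positivity*, Stanford University Press, 1968.

[KMV] A. T. Kalai, A. Moitra and G. Valiant, Efficiently learning mixtures of two Gaussians, STOC 2010.

[LM] S. Lovett and R. Meka, Constructive discrepancy minimization by walking on the edges, FOCS 2012.

[MH] T. Manole and N. Ho, Uniform convergence rates for maximum likelihood estimation under two-component Gaussian mixture models, arXiv:2006.00704.

[MV] A. Moitra and G. Valiant, Settling the polynomial learnability of mixtures of Gaussians, FOCS 2010.

[NW] X. Nguyen and Y. Wei, Optimal transport based theory for latent structured models, arXiv:2601.11465.

[vdG] S. van de Geer, *Empirical Processes in M-Estimation*, Cambridge University Press, 2000.

[Ve] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.

[WY] Y. Wu and P. Yang, Optimal estimation of Gaussian mixtures via denoised method of moments, Ann. Statist. 48 (2020).

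[ZZ] Y. Zhang and Q. Zhang, Solving the Ho–Nguyen conjecture for Gaussian mixtures: applications to mixtures of experts, arXiv:2610.27265.
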